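\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bff}{\mathbf f}
\newcommand{\bh}{\mathbf h}
\newcommand{\bk}{\mathbf k}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bN}{\mathbf N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title[Balanced mixed fourth moments]{Balanced mixed fourth moments of the Riemann zeta function}
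\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M06; Secondary 11D75, 11L07, 37A17}
\keywords{Riemann zeta function, mixed moments, rational points near surfaces, effective equidistribution}

\begin{abstract}
We prove an asymptotic formula for the mean value of $\zeta(1/2+ia_1t)\cdots\zeta(1/2+ia_4t)$ whenever the real numbers $a_j$ have sum zero and no proper subsum vanishes. For integer coefficients the error term saves a power. The main term is a sum over the rational points of the surface $x_1^{a_1}\cdots x_4^{a_4}=1$ and of its dual. The off-diagonal terms are treated by effective equidistribution in the space of four-dimensional lattices.
\end{abstract}
\maketitle

\section{Introduction}

The classical asymptotic formulae for moments of the Riemann zeta function are those of Hardy and Littlewood \cite{HL} for the second moment and of Ingham \cite{Ing} for the fourth. Heath-Brown \cite{HB} proved the latter with a power saving. For higher moments there are precise conjectures \cite{CFKRS}, and Conrey and Keating \cite{CK} have proposed that their terms reflect a stratification of rational points in the sense of Manin.

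In search of further examples of this phenomenon, Pliego \cite{Pl1,Pl2} studied the mixed moments
$$\int_0^T\zeta(1/2+iat)\zeta(1/2-ibt)\zeta(1/2-ict)\,dt.$$
He obtained asymptotic formulae for integer and algebraic coefficients within the range $0<a\le c\le b$, and pointed out that his approach is not strong enough for four factors. Analogues for Dirichlet $L$-functions, with two and three factors, are studied in \cite{FKM,FKMS}.

This paper treats four factors. For $\ba\in\R^4$ put
$$\cZ(t)=\prod_{j=1}^4\zeta(1/2+ia_jt),\qquad I_\ba(T)=\int_0^T\cZ(t)\,dt.$$
We call $\ba$ \emph{balanced} if $a_1+a_2+a_3+a_4=0$, and \emph{non-degenerate} if no non-empty proper subsum of the $a_j$ vanishes. The balanced quadruples form a three-dimensional space, in which the degenerate ones, Ingham's $(1,1,-1,-1)$ among them, occupy seven planes. Balance is exactly the condition under which the four Riemann--Siegel sums can resonate at their full length $T^{1/2}$. One therefore cannot rely on some of the variables being short, as one can when $a\le c\le b$.

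To describe the main term, write
$$\ell(\bx)=\sum_{j=1}^4a_j\log x_j,\qquad P_\bn=n_1n_2n_3n_4,\qquad \mathfrak S(c)=\sum_{\substack{\bn\in\N^4\\ \ell(\bn)=c}}P_\bn^{-1/2},$$
and
\begin{equation}\label{sigma}
\vartheta=\sum_{j=1}^4a_j\log|a_j|,\qquad \omega=\exp\Big(\frac{\pi i}4\sum_{j=1}^4\operatorname{sgn}a_j\Big),\qquad \sigma_\ba=\mathfrak S(0)+\omega\,\mathfrak S(\vartheta).
\end{equation}
We shall see that these series converge when $\ba$ is balanced and non-degenerate. Then $\omega\in\{1,\pm i\}$, and the terms with $n_1=\dots=n_4$ show that $\operatorname{Re}\sigma_\ba\ge\zeta(2)$.

\begin{thm}\label{thmint}
There is an absolute constant $\delta>0$ such that for every balanced non-degenerate $\ba\in\Z^4$ one has
$$I_\ba(T)=\sigma_\ba T+O\big(T^{1-\delta/\|\ba\|}\big),\qquad \|\ba\|=\max_j|a_j|.$$
\end{thm}

For example, $\ba=(1,1,1,-3)$ has $\omega=i$ and $\mathfrak S(0)=\sqrt3\,\mathfrak S(\vartheta)=\sum_nd_3(n^3)n^{-2}$, so that for some $\delta>0$
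$$\int_0^T\zeta(\tfrac12+it)^3\zeta(\tfrac12-3it)\,dt=\Big(1+\frac i{\sqrt3}\Big)\zeta(2)^3\prod_p\Big(1+\frac7{p^2}+\frac1{p^4}\Big)T+O(T^{1-\delta}).$$
In general $\mathfrak S(0)$ is a sum over the positive rational points of the projective surface $\ell=0$. The tangent plane at $\bx$ has coordinates $m_j=a_j/x_j$, and these satisfy $\sum a_j\log|m_j|=\vartheta$. Thus the second term in (\ref{sigma}) is the corresponding sum for the dual surface.

The asymptotic formula itself requires no Diophantine hypothesis.

\begin{thm}\label{thmreal}
For every balanced non-degenerate $\ba\in\R^4$ one has $I_\ba(T)\sim\sigma_\ba T$. If the $a_j$ are algebraic, there is $K_\ba>0$ such that
$$I_\ba(T)=\sigma_\ba T+O\Big(T\exp\big(-K_\ba(\log T)^{1/3}(\log\log T)^{-2/3}\big)\Big),$$
and if in addition $a_1,a_2,a_3$ are linearly independent over $\mathbb Q$, then $\sigma_\ba=\zeta(2)$.
\end{thm}

We know of no earlier asymptotic formula for any balanced non-degenerate quadruple. Both theorems follow from a description of all the Fourier coefficients of $\cZ$. Put
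$$\cZ_Y(t)=\sum_{P_\bn\le Y}P_\bn^{-1/2}\big(e^{-it\ell(\bn)}+\omega e^{it(\ell(\bn)-\vartheta)}\big).$$

\begin{thm}\label{thmunif}
There is an absolute constant $\delta>0$ such that for every balanced non-degenerate $\ba\in\R^4$ one has
$$\int_0^T\big(\cZ(t)-\cZ_Y(t)\big)e^{ict}\,dt\ll TY^{-\delta},$$
uniformly for $T\ge2$, $1\le Y\le T^\delta$ and $c\in\R$.
\end{thm}

The approximate functional equation leads to the inequality $|\ell(\bn)-c|\ll1/T$ in boxes $n_j\asymp N_j$, where $N=(N_1N_2N_3N_4)^{1/4}$ may be as large as $T^{1/2}$. The fourth moment of $\zeta$ bounds the number of solutions by $N^4/T+N^2T^\varepsilon$, which is also the quality of bound that the double large sieve provides (compare \cite{FI}). This just fails to suffice. For $\ba=(1,1,-1,-1)$ the term $N^2$ is genuinely present. Our main task is to show that for non-degenerate $\ba$ the values $\ell(\bn)$ are still equidistributed at the scale $N^{-2}$, whatever the shape of the box.

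\begin{thm}\label{thmcount}
There are absolute constants $\delta>0$ and $A\in\N$ with the following property. Let $\ba\in\R^4$ be balanced and non-degenerate, let $c\in\R$ and $N_1,\dots,N_4\ge1$, and put $N=(N_1N_2N_3N_4)^{1/4}$. Let $W_1,\dots,W_4$ be smooth functions supported in $[1/2,2]$, and let $V$ be a smooth function supported in $[-1,1]$ with $\int V=0$. If these five functions and their first $A$ derivatives are bounded by $1$, then
\begin{equation}\label{Sig}
\Sigma:=\sum_{\bn\in\N^4}V\big(N^2(\ell(\bn)-c)\big)\prod_{j=1}^4W_j(n_j/N_j)\ll N^{2-\delta}.
\end{equation}
\end{thm}

When the $N_j$ are equal this is a statement about rational points near a curved surface. Huang \cite{Hu} counted such points at distances exceeding $N^{-2+\varepsilon}$, and Smith \cite{Sm} used Ratner's theorems to obtain lower bounds at the critical distance. We need a power saving, and we need it in boxes whose sides differ by powers of $N$.

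To prove Theorem \ref{thmcount} we cut the cone $\ell=c$ into about $N^2$ sectors. In each of them the cone agrees with its osculating quadric to the required precision, and the solutions are the points of a unimodular lattice in a fixed bounded region. This is the setting of the work of Eskin, Margulis and Mozes \cite{EMM1,EMM2} on the Oppenheim conjecture, except that the quadric varies. As in Shah's work on expanding curves \cite{Sh}, the lattices of neighbouring sectors lie close to a unipotent orbit. We show that they equidistribute by combining a theorem of Lin \cite{Lin}, which builds on \cite{LMW}, with a linearisation argument of the type introduced by Dani and Margulis \cite{DM}.

The counting function is unbounded on the space of lattices, and the fourth moment of $\zeta$ again controls its large values only up to a factor $N^\varepsilon$. As in \cite{EMM2}, the obstruction comes from rational lines close to the surface. Our surface contains no line, so relaxing the tolerance lengthens the part of each line that is close to it. A large contribution from lines at one scale would then force an impossibly large one at a coarser scale. This comparison works in all but the most lopsided boxes, and those yield to van der Corput's method.

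We do not treat unbalanced or degenerate quadruples, and we do not compute $\delta$. Lin's theorem, which we quote from a preprint as Theorem \ref{lin}, is essential to all four results.

Section \ref{secprel} collects preliminary estimates, and Section \ref{seclop} deals with lopsided boxes. In Section \ref{seclat} we pass to the space of lattices, and in Section \ref{seclines} we bound the contribution of lines. Theorem \ref{thmcount} is proved in Section \ref{secequi} and the other theorems in Section \ref{secmom}.

From now on $\ba$ is fixed, balanced and non-degenerate. Implied constants may depend on $\ba$, on $\varepsilon$, and on sets and functions described as fixed, but exponents written $O(1)$ are bounded absolutely. We write $e(x)=e^{2\pi ix}$, and $|\cdot|$ denotes Euclidean length, Lebesgue measure or cardinality. In Sections \ref{secprel} to \ref{secequi} we keep the notation of Theorem \ref{thmcount} and take $A$ sufficiently large.

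\section{Preliminary estimates}\label{secprel}

Put $S_j(t)=\sum_nW_j(n/N_j)n^{ia_jt}$.

\begin{lem}\label{fourth}
Let $T\ge2$. One has $S_j(t)=S_j^*(t)+O(N_j(1+|t|)^{-2})$, where $\int_{-T}^T|S_j^*(t)|^4dt\ll N_j^2T(\log T)^4$. Consequently
\begin{equation}\label{hold}
\int_{-T}^T|S_1S_2S_3S_4|\,dt\ll N^4+N^2T(\log T)^4.
\end{equation}
\end{lem}

\begin{proof}
By Mellin inversion $S_j(t)=\frac1{2\pi i}\int_{(2)}\widetilde W_j(s)N_j^s\zeta(s-ia_jt)\,ds$, with $\widetilde W_j(s)\ll(1+|s|)^{-3}$. Let $S_j^*$ be the same integral on the line $\operatorname{Re}s=1/2$. The residue at $s=1+ia_jt$ is of the stated size, and the bound for $S_j^*$ follows from Minkowski's inequality and Ingham's theorem. Since $S_j\ll N_j$, we have $\prod S_j=\prod S_j^*+O(N^4(1+|t|)^{-2})$, and H\"older's inequality gives (\ref{hold}).
\end{proof}

Fix a smooth $W_0\ge0$ supported in $[1/2,2]$ with $\sum_{k\ge0}W_0(x/2^k)=1$ for $x\ge1$, and define
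$$\cN(\bN,c,\Delta)=\sum_{|\ell(\bn)-c|\le\Delta}\ \prod_{j=1}^4W_0(n_j/N_j).$$
On majorising the indicator function of $[-1,1]$ by a function whose Fourier transform is supported in $[-1,1]$, we deduce from (\ref{hold}) that
\begin{equation}\label{crude}
\cN(\bN,c,1/T)\ll N^4/T+N^2(\log T)^4\qquad(T\ge2).
\end{equation}

We shall also use the Tur\'an--Nazarov inequality \cite{Na}.

\begin{lem}\label{TN}
Let $p(s)=\sum_{k=1}^nc_ke^{\lambda_ks}$ with $c_k,\lambda_k\in\mathbb C$, let $I$ be an interval and let $F\subset I$ have positive measure. Then, with $C$ absolute,
$$\sup_I|p|\le e^{|I|\max|\operatorname{Re}\lambda_k|}\big(C|I|/|F|\big)^{n-1}\sup_F|p|.$$
\end{lem}

Finally we record the approximate functional equation. Put $q=|a_1a_2a_3a_4|^{1/2}/4\pi^2$ and
$$U(x)=\frac1{2\pi i}\int_{(1)}x^{-s}e^{s^2}\frac{ds}s,\qquad \mathcal A(t)=\sum_{\bn\in\N^4}P_\bn^{-1/2}e^{-it\ell(\bn)}U\Big(\frac{P_\bn}{qt^2}\Big).$$
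Then $U$ is real, $U(x)=1+O(x)$, and $x^kU^{(k)}(x)\ll_{k,m}(1+x)^{-m}$ for all $k,m\ge0$.

\begin{lem}\label{afe}
For $t\ge2$ one has $\cZ(t)=\mathcal A(t)+\omega e^{-i\vartheta t}\overline{\mathcal A(t)}+O(t^{-1/4})$.
\end{lem}

\begin{proof}
Let $G_\pm(s)=(qt^2)^s\prod_j\zeta(1/2+s\pm ia_jt)$. By Cauchy's theorem,
$$\cZ(t)=\frac1{2\pi i}\int_{(\varepsilon)}\big(G_+(s)+G_+(-s)\big)e^{s^2}\frac{ds}s,$$
and the range $|\operatorname{Im}s|>\log t$ is negligible. In the remaining range, Stirling's formula shows that the factor $\chi$ in the functional equation satisfies
$$\chi(\tfrac12-s+ia_jt)=\Big(\frac{|a_j|t}{2\pi}\Big)^{s-ia_jt}e^{ia_jt+(\pi i/4)\operatorname{sgn}a_j}\big(1+O(t^{\varepsilon-1})\big).$$
As $\sum a_j=0$, it follows that $G_+(-s)=\omega e^{-i\vartheta t}G_-(s)(1+O(t^{\varepsilon-1}))$. Weyl's bound \cite[Chapter V]{Ti} gives $G_-(s)\ll t^{2/3+3\varepsilon}$, so the error is $O(t^{-1/4})$. Now move the integrals of $G_+$ and $G_-$ to $\operatorname{Re}s=1$ and expand the Dirichlet series. The poles crossed are negligible because of the factor $e^{s^2}$.
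\end{proof}

\section{Lopsided boxes and the stationary phase method}\label{seclop}

In proving Theorem \ref{thmcount} we may suppose that $N$ is large. Put $\eta=10^{-6}$. We call $\bN$ \emph{lopsided} if some non-empty proper subset $J$ of $\{1,2,3,4\}$ satisfies
\begin{equation}\label{lop}
\prod_{j\in J}N_j\ge N^{|J|+1-\eta}.
\end{equation}
In this case a very small amount of cancellation in an exponential sum will be enough.

\begin{lem}\label{vdc}
Let $\alpha_1,\dots,\alpha_4$ be fixed real numbers, let $X$ be large, and let $M_j\gg1$. Suppose that $P=M_1M_2M_3M_4$ lies in $[X^{9/10},X^{11/10}]$, and that $\alpha_j\notin\{0,1\}$ whenever $M_j\ge X^{1/20}$. Then, for any box $\mathcal B$ on which $m_j\asymp M_j$,
$$S:=\sum_{\bm\in\mathcal B}e\Big(X\prod_j(m_j/M_j)^{\alpha_j}\Big)\ll PX^{-10\eta}.$$
\end{lem}

\begin{proof}
Let $K=\{j:M_j\ge X^{1/20}\}$ and $P_1=\prod_{j\in K}M_j$, so that $X^{3/4}\le P_1\ll X^{11/10}$. Fix $i\in K$ and define $\theta$ by
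$$(P_1^2/M_i)^\theta=P_1^2X^{-1}M_i^{-1/2}.$$
The right side is at least $P_1^{3/2}/X\ge X^{1/8}$, and $XM_i^{-1/2}>1$. Hence $1/18\le\theta<1$, and $H_j=M_j^\theta$ is at least $X^{1/360}$ for $j\in K$.

Apply the Weyl--van der Corput inequality \cite[Lemma 2.5]{GK} once in $m_i$ and twice in each other $m_j$ with $j\in K$, with shifts up to $H_j$. There are $k\le7$ shifts, and the product of their ranges is $H^*=(P_1^2/M_i)^\theta$. We obtain
$$|S/P|^{2^k}\ll X^{-1/360}+\frac1{H^*P}\sum_{h_1,\dots,h_k\ge1}|S_{\bh}|,$$
where $S_\bh$ is the sum, over a box, with the differenced phase. This phase is a product of functions of one variable. Its derivative in $m_i$ is monotonic, and since $\alpha_j(\alpha_j-1)\ne0$ for $j\in K$, it has exact order
$$Xh_1\cdots h_kP_1^{-2}=M_i^{-1/2}h_1\cdots h_k/H^*.$$
The Kusmin--Landau inequality \cite[Theorem 2.1]{GK} gives $S_\bh\ll PM_i^{-1/2}H^*/(h_1\cdots h_k)$. Hence $|S/P|^{2^k}\ll X^{-1/360}$, and $360\cdot2^7<10^5$.
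\end{proof}

\begin{prop}\label{proplop}
If $\bN$ is lopsided then $\Sigma\ll N^{2-\eta/2}$.
\end{prop}

\begin{proof}
Write $V(u)=\int\widehat V(\xi)e^{i\xi u}d\xi$, so that
$$\Sigma=N^{-2}\int_\R\widehat V(t/N^2)e^{-ict}S_1(t)\cdots S_4(t)\,dt.$$
Since $\int V=0$, we have $\widehat V(\xi)\ll\min(|\xi|,|\xi|^{-2})$. By (\ref{hold}) the ranges $|t|\ll N^{2-\eta}$ and $|t|\gg N^{2+\eta}$ contribute $O(N^{2-\eta}(\log N)^4)$. After a smooth dyadic partition, and conjugation for negative $t$, it is enough to prove
\begin{equation}\label{calI}
\mathcal I:=\frac1T\int w(t/T)e^{-ict}S_1(t)\cdots S_4(t)\,dt\ll N^{2-3\eta}
\end{equation}
for $N^{2-\eta}\le T\le N^{2+\eta}$, where $w$ is supported in $[1/2,2]$ and has bounded derivatives.

Let $J$ satisfy (\ref{lop}). For $j\in J$ and $t\asymp T$ put $t_j=|a_j|t/2\pi$. Poisson summation and stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Ho} give
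\begin{equation}\label{B}
S_j(t)=e^{-(\pi i/4)\operatorname{sgn}a_j}\sum_{m\ge1}\frac{t_j^{1/2}}mW_j\Big(\frac{t_j}{mN_j}\Big)\Big(\frac{t_j}{em}\Big)^{ia_jt}+O(T^{-1/2}).
\end{equation}
Here the $O(T/N_j)$ frequencies with $|m|\asymp T/N_j$ each produce an error $O(N_jT^{-3/2})$, and any other frequency contributes $O(N_j(T+|m|N_j)^{-4})$. By Lemma \ref{fourth} and H\"older's inequality, the errors in (\ref{B}) change $\mathcal I$ by $O(N^2T^{-1/3})$.

Put $\lambda=\sum_{j\in J}a_j\ne0$, and
$$(M_j,\alpha_j)=(T/N_j,\ a_j/\lambda)\quad(j\in J),\qquad (M_j,\alpha_j)=(N_j,\ -a_j/\lambda)\quad(j\notin J).$$
We may assume $M_j\gg1$, since otherwise the sum in (\ref{B}) is empty. By (\ref{lop}),
$$P=M_1M_2M_3M_4=T^{|J|}N^4\prod_{j\in J}N_j^{-2}\le N^{2+5\eta}\le TN^{6\eta}.$$
The integrand in (\ref{calI}) has become a sum over $m_j\asymp M_j$. Each term is $N^2P^{-1/2}$ times a smooth function of $t/T$ and the $m_j/M_j$ with bounded derivatives, times
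$$\exp\big(i\lambda t\log(t/et_0)\big),\qquad t_0=c_1\prod_jm_j^{\alpha_j},$$
where $c_1>0$ is independent of $t$ and $\bm$. Stationary phase in $t$ gives
$$\mathcal I=N^2(PT)^{-1/2}\sum_{m_j\asymp M_j}G(m_1/M_1,\dots,m_4/M_4)e^{-i\lambda t_0}+O(N^2T^{-1/3}).$$
The function $G$ has bounded derivatives, and it vanishes identically unless $X=|\lambda|c_1\prod M_j^{\alpha_j}/2\pi$ satisfies $X\asymp T$. If $P<X^{9/10}$, the trivial estimate proves (\ref{calI}).

Suppose that $P\ge X^{9/10}$. No $\alpha_j$ is zero. By non-degeneracy, $\alpha_j=1$ only if $J$ or its complement is $\{j\}$, and then (\ref{lop}) gives $M_j\le N^{2\eta}$. So Lemma \ref{vdc} applies after partial summation, and its contribution to $\mathcal I$ is $O(N^2(P/T)^{1/2}T^{-10\eta})$. This proves (\ref{calI}).
\end{proof}

\section{Passage to the space of lattices}\label{seclat}

From here until the end of Section \ref{secequi} we assume that $\bN$ is not lopsided. The sum $\Sigma$ is empty unless $c'=c-\ell(\bN)$ is bounded. Let $d$ be the diagonal matrix with entries $d_j=(N/N_j)\exp(-c'a_j/\sum_ia_i^2)$. Then $\ell(d\bn)=\ell(\bn)-c$, and
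\begin{equation}\label{adm}
\det d=1,\qquad\prod_{j\in J}d_j\gg N^{\eta-1}\quad\text{for every }J\subset\{1,2,3,4\}.
\end{equation}
Thus
\begin{equation}\label{Sig2}
\Sigma=\sum_{\bv\in d\Z^4}W(\bv/N)V(N^2\ell(\bv)),
\end{equation}
where $W$ has $A$ bounded derivatives and is supported in a fixed compact subset of $(0,\infty)^4$.

We introduce coordinates adapted to the cone $\ell=0$ at the point $\one=(1,1,1,1)$. Let $B(\bx,\bx')=\sum a_jx_jx_j'$, so that $B(\one,\one)=0$. Fix $\bff$ with $B(\bff,\bff)=0$ and $B(\one,\bff)=1$. Let $E$ be the $B$-orthogonal complement of $\one$ and $\bff$, a plane on which $B$ is non-degenerate. We write $(r,\by,z)$ for $\bx=r\one+\by+z\bff$ with $\by\in E$, so that $z=\sum a_jx_j$. Define
\begin{gather*}
Q(\bx)=rz-\tfrac12B(\by,\by),\qquad g_\tau(r,\by,z)=(r/\tau,\by,\tau z),\\
u(\bw)(r,\by,z)=\big(r,\ \by+r\bw,\ z+B(\by,\bw)+\tfrac12rB(\bw,\bw)\big)\qquad(\bw\in E).
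\end{gather*}
The maps $g_\tau$ and $u(\bw)$ preserve $Q$, and $g_\tau$ also preserves $B$.

Let $\ft=\{\bh\in\R^4:\sum h_j=\sum a_jh_j=0\}$. For $\bh\in\ft$ the matrix $e^\bh=\operatorname{diag}(e^{h_j})$ has determinant $1$ and preserves $\ell$. The $E$-component $\bw(\bh)$ of $\bh$ defines an isomorphism $\ft\to E$, and we normalise Lebesgue measure on $\ft$ so that this isomorphism preserves measure.

In the coordinates $(r,\by,z)$, the block of $\operatorname{diag}(\bh)$ taking $r$ to $z$ is $B(\one,\bh)=0$. The blocks taking $r$ to $\by$ and $\by$ to $z$ are $r\mapsto r\bw(\bh)$ and $\by\mapsto B(\by,\bw(\bh))$. For $\tau\ge1$, conjugation by $g_\tau$ multiplies these two blocks by $\tau$ and enlarges none of the remaining ones. On exponentiating we get
\begin{equation}\label{unip}
g_\tau e^\bh g_\tau^{-1}=u(\tau\bw(\bh))+O(1/\tau)\qquad(\bh\in\ft,\ |\bh|\ll1/\tau).
\end{equation}

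Since $\R^4=\R\one\oplus\ft\oplus\R\bff$, each $\bv\in(0,\infty)^4$ determines $\rho\in\R$ and $\bh(\bv)\in\ft$ by
\begin{equation}\label{logv}
(\log v_j)_j=\rho\one-\bh(\bv)+\ell(\bv)\bff.
\end{equation}

\begin{lem}\label{patch}
Let $\tau$ be large, $\bk\in\ft$, $\bv\in\R^4$ and $\bx=(r,\by,z)=g_\tau e^\bk\bv$.

\emph{(i)} If $\bk$ is bounded and $\bx$ lies in a fixed compact subset of $\{r>0\}$, then $\bv\in(0,\infty)^4$ and, with errors $O(1/\tau)$,
$$\bv/\tau=re^{-\bk}\one,\qquad\tau\bw(\bk-\bh(\bv))=\by/r,\qquad\tau^2\ell(\bv)=Q(\bx)/r^2.$$

\emph{(ii)} Conversely, if $v_j\asymp\tau$ for all $j$, $\ell(\bv)\ll\tau^{-2}$ and $|\bk-\bh(\bv)|\ll1/\tau$, then $\bk$ is bounded and $\bx$ lies in a fixed compact subset of $\{r>0\}$.
\end{lem}

\begin{proof}
For (i), write $e^\bk\bv=\tau r(\one+\by/\tau r+z\bff/\tau^2r)$, expand the logarithms of the coordinates to second order, and compare with (\ref{logv}). For (ii), exponentiating (\ref{logv}) gives $e^\bk\bv=e^\rho(\one+\bk-\bh(\bv)+O(\tau^{-2}))$ with $e^\rho\asymp\tau$, and vectors in $\ft$ have $z=0$.
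\end{proof}

Let $\mathcal X=\mathrm{SL}_4(\R)/\mathrm{SL}_4(\Z)$ be the space of unimodular lattices, with its invariant probability measure $\mu$. For $\Lambda\in\mathcal X$ with successive minima $\lambda_1\le\dots\le\lambda_4$ put $\beta(\Lambda)=\max(1/\lambda_1,\lambda_4)\ge1$. Since $\lambda_1\lambda_2\lambda_3\lambda_4\asymp1$, a fixed bounded set $\cD$ satisfies
\begin{equation}\label{lip}
|\Lambda\cap\cD|\ll\prod_i(1+1/\lambda_i)\ll\beta(\Lambda)+(\lambda_1\lambda_2)^{-1}\ll\beta(\Lambda)^2.
\end{equation}
The lattices attached to our problem are
$$\Lambda(\tau,\bk)=g_\tau e^\bk d\,\Z^4\qquad(\bk\in\ft).$$

\begin{lem}\label{beta}
For any fixed bounded $\Omega\subset\ft$ and $N^{1-\eta}\le\tau\le N$ one has
$$\int_\Omega\beta(\Lambda(\tau,\bk))^2\,d\bk\ll(\log N)^6.$$
\end{lem}

\begin{proof}
We first claim that, uniformly for unit vectors $\bx$ and $\xi>0$,
\begin{equation}\label{morse}
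\big|\{\bk\in\Omega:|B(\one,e^\bk\bx)|\le\xi\}\big|\ll\xi\log(2+1/\xi).
\end{equation}
Indeed, if the function $\bk\mapsto B(\one,e^\bk\bx)$ and its gradient vanish at $\bk$, then $e^\bk\bx$ is $B$-orthogonal to $\one$ and $\ft$, so it is a non-zero multiple of $\one$. The Hessian is then the same multiple of $B|_\ft$, which is non-degenerate. Compactness and the Morse lemma with parameters give (\ref{morse}).

We next show that the set of $\bk\in\Omega$ with $\lambda_1(\Lambda(\tau,\bk))\le s$ has measure $O(s^2(\log N)^5)$. We may assume that $s$ is less than a small constant. For such $\bk$ there is a non-zero $\bv\in d\Z^4$ with
$$e^\bk\bv=(r,\by,z),\qquad r\ll s\tau,\quad|\by|\ll s,\quad z\ll s/\tau.$$
Let $\rho\le|\bv|<2\rho$, with $\rho\ll s\tau$ a power of $2$. By (\ref{morse}), each $\bv$ accounts for a set of $\bk$ of measure $O(s(\tau\rho)^{-1}\log N)$. Let $C$ be a large constant.

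Suppose that $\rho\ge Cs$. After a change of sign, all $v_j\asymp\rho$, and
$$\ell(\bv)=\ell(e^\bk\bv)\ll s/\tau\rho+s^2/\rho^2\ll\rho^{-2}.$$
The positive integers $v_j/d_j$ lie in $O(1)$ dyadic boxes whose sides have geometric mean $\asymp\rho$. In particular $\rho\gg1$, and (\ref{crude}) shows that there are $O(\rho^2(\log N)^4)$ such $\bv$. Summing over $\rho\ll s\tau$ gives the measure $O(s^2(\log N)^5)$.

Suppose that $\rho<Cs$, and let $J=\{j:v_j\ne0\}$. If $J=\{j\}$, then $|z|\gg d_j\gg1/\tau$ by (\ref{adm}), which is impossible for small $s$. For $|J|\ge2$ the number of $\bv$ is $O(\rho^{|J|}/\prod_Jd_j)=O(\rho^2\tau)$, again by (\ref{adm}). Summing over $\rho<Cs$ gives $O(s^2\log N)$.

Since (\ref{adm}) also gives $\lambda_1\gg\tau^{-2}$, a dyadic summation over $s$ yields $\int_\Omega\lambda_1^{-2}d\bk\ll(\log N)^6$.

Finally, the $B$-dual of $\Lambda(\tau,\bk)$ is $g_\tau e^{-\bk}d^*\Z^4$ with $d_j^*=1/|a_j|d_j$, and its first minimum is $\asymp1/\lambda_4$. We have $\det d^*\asymp1$ and $\prod_Jd_j^*\asymp\prod_{j\notin J}d_j\gg1/\tau$. These are the only properties of $d$ used above, so the same bound holds for $\int_\Omega\lambda_4^2\,d\bk$.
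\end{proof}

Fix $\psi\in C_c^\infty(E)$ with $\int\psi=1$. For $\bk\in\ft$ put
$$\Phi_\bk(\bx)=W(re^{-\bk}\one)\,V\big(Q(\bx)/r^2\big)\,\psi(\by/r),\qquad\widetilde\Phi_\bk(\Lambda)=\sum_{\bx\in\Lambda}\Phi_\bk(\bx),$$
with $\Phi_\bk=0$ for $r\le0$. Then $\Phi_\bk(\bx)$ vanishes unless $\bk$ lies in a fixed disc and $\bx$ in a fixed compact subset of $\{r>0\}$. Integrating first over $z$ shows that $\int\Phi_\bk(\bx)\,d\bx=0$.

\begin{prop}\label{reduce}
One has
$$\Sigma=N^2\int_\ft\widetilde\Phi_\bk(\Lambda(N,\bk))\,d\bk+O\big(N(\log N)^6\big).$$
\end{prop}

\begin{proof}
Insert $1=N^2\int_\ft\psi(N\bw(\bk-\bh(\bv)))\,d\bk$ into (\ref{Sig2}), and put $\bx=g_Ne^\bk\bv$. By Lemma \ref{patch}, the difference
$$W(\bv/N)V(N^2\ell(\bv))\psi\big(N\bw(\bk-\bh(\bv))\big)-\Phi_\bk(\bx)$$
is $O(1/N)$, and it vanishes unless $\bk$ and $\bx$ are bounded. Now use (\ref{lip}) and Lemma \ref{beta}.
\end{proof}

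\section{The contribution of rational lines}\label{seclines}

Lemma \ref{beta} and (\ref{lip}) leave open the possibility that lattices with large $\beta$ dominate the integral in Proposition \ref{reduce}. In this section we exclude it.

\begin{prop}\label{cusp}
Fix a bounded set $\Omega\subset\ft$ and a compact set $\cD\subset\{r>0\}$. For $1\le D\le N^\eta$, let $\Omega_D$ be the set of $\bk\in\Omega$ with $\beta(\Lambda(N,\bk))>D$. Then
$$\int_{\Omega_D}|\Lambda(N,\bk)\cap\cD|\,d\bk\ll D^{-1/5}(\log N)^6.$$
\end{prop}

A projective line is a two-dimensional subspace of $\R^4$, which we call a plane. It is rational for a lattice if it meets the lattice in a subgroup of rank two, and its covolume is then that of this subgroup.

\begin{lem}\label{planes}
Let $C$ be fixed and $\Lambda\in\mathcal X$. The reciprocals of the covolumes of the $\Lambda$-rational planes of covolume at most $C$ have sum $O(\beta(\Lambda)^2)$.
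\end{lem}

\begin{proof}
Each plane corresponds to a pair of opposite primitive vectors of $\wedge^2\Lambda$, whose length is its covolume. A reduced basis of $\Lambda$ gives an almost orthogonal basis of $\wedge^2\Lambda$ with lengths $\asymp\lambda_i\lambda_j$. The three smallest of these products are
$$\mu_1=\lambda_1\lambda_2,\qquad\mu_2=\lambda_1\lambda_3,\qquad\mu_3=\min(\lambda_1\lambda_4,\lambda_2\lambda_3)\ll1,$$
and the others are $\gg1$. Apart from the first basis vector and its negative, all primitive vectors have length $\gg\mu_2$. For $\mu_2\ll s\ll1$ there are $O(s^2/\mu_1\mu_2\mu_3)$ vectors of length at most $s$. The sum is therefore $O(1/\mu_1+1/\mu_1\mu_2\mu_3)$. Here $\mu_1\ge\lambda_1^2$ and $\mu_1\mu_2\mu_3\asymp\min(\lambda_1^2,\lambda_4^{-2})$.
\end{proof}

For a plane $\Pi$, parametrise its unit circle by arc length as $\bp(\theta)$, and put $\phi_\Pi(\theta)=\ell(\bp(\theta))$ wherever $\bp(\theta)$ has positive coordinates. Define
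$$\Theta_\Pi(\gamma,\Delta,\Delta')=\big\{\theta:\ \min_jp_j(\theta)\ge\gamma,\ \ |\phi_\Pi(\theta)|\le\Delta,\ \ |\phi_\Pi'(\theta)|\le\Delta'\big\}.$$
The next lemma expresses the fact that our surface contains no line.

\begin{lem}\label{dilate}
Fix $\gamma>0$. There is a constant $C$ such that for every plane $\Pi$, all sufficiently small $\Delta>0$, all $\Delta'>0$ and $1\le L\le\Delta^{-1/6}$,
$$|\Theta_\Pi(\gamma,\Delta,\Delta')|\ll L^{-1}\,|\Theta_\Pi(\gamma/2,CL^5\Delta,CL^4\Delta')|.$$
\end{lem}

\begin{proof}
Write $\phi=\phi_\Pi$, and assume that $\Theta=\Theta_\Pi(\gamma,\Delta,\Delta')$ has positive measure. We have $\phi'=F/p_1p_2p_3p_4$, where $F$ is a linear combination of $1$, $e^{\pm2i\theta}$ and $e^{\pm4i\theta}$.

The function $F$ is not identically zero. Otherwise the rational form $\sum a_j\,dx_j/x_j$ would vanish on $\Pi$. The restrictions of the $x_j$ to $\Pi$ are non-zero and fall into at least two proportionality classes. Taking residues would show that the $a_j$ in each class have sum zero, contrary to non-degeneracy. The planes containing a unit vector with all coordinates at least $\gamma$ form a compact set, so $\sup|F|\gg1$ uniformly in $\Pi$.

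It follows that $\phi$ has $O(1)$ intervals of monotonicity and that $\Theta$ is a union of $O(1)$ intervals. Let $I$ be the longest. The variation of $\phi$ on $I$ is $O(\Delta)$, so Lemma \ref{TN} gives
$$|I|^5\ll|I|\sup_I|F|\ll\int_I|\phi'|\ll\Delta.$$
The concentric interval $I'$ of length $L|I|\ll\Delta^{1/30}$ thus has $\min p_j\ge\gamma/2$ throughout. By Lemma \ref{TN} again, on $I'$ we have
$$|\phi'|\ll L^4\sup_I|F|\ll L^4\min(\Delta',\Delta/|I|),$$
and hence $|\phi|\ll L^5\Delta$. So $I'$ lies in the larger set, and $|I'|\gg L|\Theta|$.
\end{proof}

From now on $\Pi$ is rational for $d\Z^4$. Let $\cH(\Pi)$ be its covolume, and let $\cH_{\tau,\bk}(\Pi)$ be the covolume of $g_\tau e^\bk\Pi$ in $\Lambda(\tau,\bk)$.

\begin{lem}\label{covol}
Let $\bv=|\bv|\bp(\theta)\in\Pi$, $\bk$ and $\tau$ be as in Lemma \ref{patch}\emph{(i)}. Then
$$\cH_{\tau,\bk}(\Pi)\asymp\cH(\Pi)\big(1/\tau+|\phi'_\Pi(\theta)|\big).$$
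\end{lem}

\begin{proof}
We have $|\bv|\asymp\tau$ and $e^\bk\bp(\theta)=r_0(\one+O(1/\tau))$ with $r_0\asymp1$. Subtract a bounded multiple of $\bp(\theta)$ from $\bp'(\theta)$ to obtain $\bu$ with $e^\bk\bu=(0,\by',z')$. Then $|\by'|+|z'|\asymp1$. The vector $\bx=g_\tau e^\bk\bv$ is bounded and has $r\gg1$, so
$$\cH_{\tau,\bk}(\Pi)=\frac{\cH(\Pi)}{|\bv|}\,\big|\bx\wedge(0,\by',\tau z')\big|\asymp\cH(\Pi)(1/\tau+|z'|).$$
Since $\sum a_j=0$, we also have
$$\phi'_\Pi(\theta)=\sum_ja_j\frac{u_j}{p_j(\theta)}=\sum_ja_j\frac{(e^\bk\bu)_j}{(e^\bk\bp(\theta))_j}=\frac{z'}{r_0}+O(1/\tau).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
By (\ref{lip}) and Lemma \ref{beta} we may assume that $D$ is large. Let $\Lambda=\Lambda(N,\bk)$ have $\beta>D$. If $(\lambda_1\lambda_2)^{-1}\le\beta^{3/2}$, then $|\Lambda\cap\cD|\ll D^{-1/2}\beta^2$, and such $\bk$ make an acceptable contribution.

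Otherwise $\lambda_2\le D^{-1/2}$ and $\lambda_3\gg D^{1/2}$. All points of $\Lambda\cap\cD$ then lie in one plane, which has covolume at most $1/D$ and a fundamental parallelogram of diameter $O(D^{-1/2})$. Let $\cD_1\subset\{r>0\}$ be a fixed compact neighbourhood of $\cD$. The number of these points is at most the area of the part of the plane in $\cD_1$, divided by its covolume. Such a ratio is invariant under linear maps. So these $\bk$ contribute at most $\mathcal M(N,1/D;\Omega,\cD_1)$, where
$$\mathcal M(\tau,s;\Omega,\cD)=\int_\Omega\ \sum_{\cH_{\tau,\bk}(\Pi)\le s}\frac{\operatorname{area}\{\bv\in\Pi:g_\tau e^\bk\bv\in\cD\}}{\cH(\Pi)}\,d\bk.$$
Each summand is $O(1/\cH_{\tau,\bk}(\Pi))$. Hence, for fixed $C$, $\Omega$ and $\cD$, Lemmata \ref{planes} and \ref{beta} give
\begin{equation}\label{mass}
\mathcal M(\tau,C;\Omega,\cD)\ll(\log N)^6\qquad(N^{1-\eta}\le\tau\le N).
\end{equation}

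Consider a triple $(\Pi,\bv,\bk)$ counted in $\mathcal M(N,1/D;\Omega,\cD_1)$, with $\bv=|\bv|\bp(\theta)$. Lemma \ref{patch}(i) shows that $v_j\asymp N$, that $\phi_\Pi(\theta)\ll N^{-2}$, and that $\bk$ lies in a set of measure $O(N^{-2})$ determined by $\bv$. Lemma \ref{covol} gives $\cH(\Pi)\ll N/D$ and $\phi_\Pi'(\theta)\ll1/D\cH(\Pi)$. In polar coordinates we obtain, with suitable constants $\gamma$ and $C_1$,
$$\mathcal M(N,1/D;\Omega,\cD_1)\ll\sum_{\cH(\Pi)\le C_1N/D}\frac{\big|\Theta_\Pi\big(\gamma,C_1N^{-2},C_1/D\cH(\Pi)\big)\big|}{\cH(\Pi)}.$$
Apply Lemma \ref{dilate} with $L=D^{1/5}$, and put $\tau=N/L^3\ge N^{1-\eta}$. Since $L$ is large, the right side is
\begin{equation}\label{coarse}
\ll L^{-1}\sum_{\cH(\Pi)\le\tau}\frac{\big|\Theta_\Pi\big(\gamma/2,\tau^{-2},1/\cH(\Pi)\big)\big|}{\cH(\Pi)}.
\end{equation}

We now reverse the argument at the scale $\tau$. For $\Pi$ in the last sum, consider the pairs $(\bv,\bk)$ with $\bv=|\bv|\bp(\theta)$, where $\theta$ lies in the set $\Theta_\Pi$ shown, $\tau\le|\bv|\le2\tau$ and $|\bk-\bh(\bv)|\le1/\tau$. These pairs have measure $\asymp|\Theta_\Pi|$. By Lemma \ref{patch}(ii), $\bk$ lies in a fixed bounded set $\Omega_2$ and $g_\tau e^\bk\bv$ in a fixed compact set $\cD_2\subset\{r>0\}$. By Lemma \ref{covol}, $\cH_{\tau,\bk}(\Pi)\le C_2$ for a constant $C_2$. So (\ref{coarse}) is $O(L^{-1}\mathcal M(\tau,C_2;\Omega_2,\cD_2))$, and (\ref{mass}) completes the proof.
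\end{proof}

\section{Effective equidistribution and proof of Theorem \ref{thmcount}}\label{secequi}

Let $H=\mathrm{SO}(Q)^\circ$, with Lie algebra $\mathfrak h$. A fixed linear change of variables takes $Q$ to a multiple of $x_2x_3-x_1x_4$ or of $x_2^2+x_3^2-2x_1x_4$. It takes $g_\tau$ to $\operatorname{diag}(\tau,1,1,1/\tau)$ and $u(E)$ to the corresponding expanding horospherical subgroup of $H$. Lin's theorem \cite[Theorem 1.1 and Remark 1.2]{Lin} is stated in those coordinates, with a condition on the injectivity radius at $\Lambda$. That radius is $\gg\beta(\Lambda)^{-2}$, so in our notation the theorem reads as follows.

\begin{thm}[Lin]\label{lin}
There are a parallelogram $\mathcal P\subset E$, a Sobolev norm $\mathcal S$ on $C_c^\infty(\mathcal X)$ and an absolute constant $C_0\ge1$ with the following property. Let $\Lambda\in\mathcal X$, let $R$ exceed a sufficiently large multiple of $\beta(\Lambda)^{C_0}$, and let $L\ge R^{C_0}$. Then at least one of the following holds.

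\emph{(a)} For every $f\in C_c^\infty(\mathcal X)$,
$$\frac1{|\mathcal P|}\int_{\mathcal P}f(g_Lu(\bw)\Lambda)\,d\bw=\int_{\mathcal X}f\,d\mu+O\big(\mathcal S(f)R^{-1/C_0}\big).$$

\emph{(b)} There is $\Lambda'\in\mathcal X$ at distance $O(L^{-1/C_0})$ from $\Lambda$ whose orbit $H\Lambda'$ is periodic and has volume $O(R)$.
\end{thm}

We first put alternative (b) in arithmetic form. Write $\|\cdot\|$ for the largest absolute value of a coefficient of a quadratic form. Call $\Lambda$ \emph{$(R,\Delta)$-special} if $\beta(\Lambda)\le R$ and there are a quadratic form $Q'$ with $\|Q'-Q\|\le\Delta$ and a number $0<\kappa\le R$ such that $\kappa Q'$ takes integer values on $\Lambda$.

\begin{lem}\label{periodic}
If \emph{(b)} holds in Theorem \ref{lin}, then $\Lambda$ is $(R_1,\Delta)$-special with $R_1=R^{O(1)}$ and $\Delta\ll L^{-1/C_0}$.
\end{lem}

\begin{proof}
For a periodic orbit $H\Lambda'$, the set $\{M\in\mathfrak h:M\Lambda'\subset\Lambda'\}$ is a lattice in $\mathfrak h$. The square of its covolume is, up to a constant, the discriminant of the orbit. By Einsiedler, Margulis and Venkatesh \cite[Proposition 17.1]{EMV}, the discriminant is bounded by a constant times a fixed power of the volume of the orbit, and hence by $R^{O(1)}$.

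As $\beta(\Lambda')\ll R$, we may write $\Lambda'=g\Z^4$ with $g$ and $g^{-1}$ of norm $O(R)$. By Minkowski's second theorem, $g^{-1}\mathfrak hg$ is spanned by integer matrices with entries $R^{O(1)}$. The quadratic forms annihilated by these matrices are the multiples of $Q\circ g$. Cramer's rule therefore gives a positive multiple $\kappa Q\circ g$ with integer coefficients of size $R^{O(1)}$, and comparison of determinants gives $\kappa\le R^{O(1)}$. Finally $\Lambda'=g'\Lambda$ with $g'=1+O(L^{-1/C_0})$, and we take $Q'=Q\circ g'$.
\end{proof}

Special lattices are rare because our surface is not a quadric.

\begin{lem}\label{avoid}
Fix a bounded set $\Omega\subset\ft$. For large $\tau$, $R\ge1$ and $\Delta>0$, the set of $\bk\in\Omega$ for which $\Lambda(\tau,\bk)$ is $(R,\Delta)$-special has measure $O((R^6\Delta)^{1/10})$.
\end{lem}

\begin{proof}
A non-zero linear form $h_i+h_j-h_k-h_l$ that vanishes on $\ft$ is a multiple of $\sum a_jh_j$, because its coefficients have sum zero. Non-degeneracy excludes this. We may therefore fix $\bh\in\ft$ for which the ten sums $h_i+h_j$ with $i\le j$ are distinct. By Fubini's theorem it is enough to treat $\Lambda_s=\Lambda(\tau,\bk_0+s\bh)$ for $s$ in a fixed bounded open interval $I$. Put $\Delta_1=\gamma R^{-6}$ with $\gamma$ a small constant. We may assume that $\Delta<\Delta_1$.

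Let $\Lambda_{s_0}$ be special, with data $Q'$ and $\kappa$. The form
$$Q_s=Q'\circ g_\tau e^{(s_0-s)\bh}g_\tau^{-1}$$
has the same determinant as $Q'$, and $\kappa Q_s$ is integer valued on $\Lambda_s$. Let $I(s_0)$ be the component of $\{s\in I:\|Q_s-Q\|<\Delta_1\}$ containing $s_0$. If $q_{ij}$ are the coefficients of $Q'\circ g_\tau$ in the standard coordinates, then
$$Q_s(\one)=\tau^2\sum_{i\le j}q_{ij}e^{(s_0-s)(h_i+h_j)}.$$
The determinant of $Q'\circ g_\tau$ has absolute value $\asymp1$, so some $|q_{ij}|\gg1$. The exponentials being linearly independent, $\sup_I|Q_s(\one)|\gg\tau^2$. Hence $I(s_0)\ne I$, and some coefficient of $Q_s-Q$ has absolute value $\Delta_1$ at an endpoint of $I(s_0)$.

Suppose that $s\in I(s_0)$ and that $\Lambda_s$ is special, with data $Q''$ and $\kappa'$. Take a basis of $\Lambda_s$ with lengths $O(R)$, and let $\mathbf c$, of size $O(R^2)$, be the coefficient vector of $Q$ in this basis. The coefficient vectors of $\kappa Q_s$ and $\kappa'Q''$ are integral, and they equal $\kappa(\mathbf c+O(R^2\Delta_1))$ and $\kappa'(\mathbf c+O(R^2\Delta_1))$. Their $2\times2$ minors are $O(R^6\Delta_1)$, and so vanish when $\gamma$ is small. Thus $Q_s=\xi Q''$ with $\xi$ close to $1$. Determinants give $\xi^4=\det Q'/\det Q''=1+O(\Delta)$, whence $\|Q_s-Q\|\ll\Delta$.

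Each coefficient of $Q_s-Q$ is a combination of at most eleven exponentials with fixed exponents. By Lemma \ref{TN}, the $s\in I(s_0)$ with $\Lambda_s$ special have measure $O((\Delta/\Delta_1)^{1/10}|I(s_0)|)$. Any compact set of such parameters in $I$ is covered by finitely many intervals $I(s_0)$, with no point lying in more than two of them. The lemma follows on summing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcount}]
By Propositions \ref{proplop} and \ref{reduce} it remains to save a power of $N$ in $\int_\ft\widetilde\Phi_\bk(\Lambda(N,\bk))\,d\bk$. Define $L$, $R$, $D$ and $\tau$ by
$$L=N^\eta=R^{C_2},\qquad R=D^{C_1},\qquad\tau=N/L,$$
where $C_1$ and then $C_2$ are sufficiently large absolute constants.

Convolve the indicator function of $\{\beta\le2D\}$ with a fixed smooth probability density on $\mathrm{SL}_4(\R)$ supported near the identity. This gives $\chi_D:\mathcal X\to[0,1]$ with bounded derivatives, equal to $1$ where $\beta\le D$ and to $0$ where $\beta>4D$. Put $f_\bk=\chi_D\widetilde\Phi_\bk$. By Proposition \ref{cusp}, replacing $\widetilde\Phi_\bk$ by $f_\bk$ changes the integral by $O(D^{-1/5}(\log N)^6)$.

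By (\ref{lip}), the function $f_\bk$, its gradient in $\bk$ and its Lie derivatives of order at most $A$ are $O(D^2)$. In particular $\mathcal S(f_\bk)\ll D^{O(1)}$. Siegel's mean value theorem gives $\int\widetilde\Phi_\bk\,d\mu=\int\Phi_\bk=0$. Applied to a lattice and its dual, it also gives $\mu(\beta>s)\ll s^{-4}$. Therefore
\begin{equation}\label{mean}
\int_{\mathcal X}f_\bk\,d\mu\ll\int_{\beta>D}\beta^2\,d\mu\ll D^{-2}.
\end{equation}

For $\bw\in\mathcal P$ let $\bh\in\ft$ satisfy $\tau\bw(\bh)=\bw$. By (\ref{unip}),
$$\Lambda(N,\bk+\bh)=g_L\big(g_\tau e^\bh g_\tau^{-1}\big)\Lambda(\tau,\bk)=\big(1+O(L^2/\tau)\big)g_Lu(\bw)\Lambda(\tau,\bk).$$
Translating $\bk$ by $\bh$ and averaging over $\bw$, we find for a fixed disc $\Omega$ that
$$\int_\ft f_\bk(\Lambda(N,\bk))\,d\bk=\int_\Omega\frac1{|\mathcal P|}\int_{\mathcal P}f_\bk\big(g_Lu(\bw)\Lambda(\tau,\bk)\big)\,d\bw\,d\bk+O(D^2L^3/N).$$

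We apply Theorem \ref{lin} to $\Lambda(\tau,\bk)$. By Lemma \ref{beta}, its hypothesis on $R$ fails on a set of measure $O(R^{-2/C_0}(\log N)^6)$. By Lemmata \ref{periodic} and \ref{avoid}, alternative (b) occurs on a further set of measure $O(R^{O(1)}L^{-1/(10C_0)})$. On these two sets we use $f_\bk\ll D^2$. Elsewhere (a) and (\ref{mean}) bound the inner average by $O(D^{-2}+D^{O(1)}R^{-1/C_0})$. With our choice of $C_1$ and $C_2$ the total is $O(1/D)$. Hence $\Sigma\ll N^2D^{-1/5}(\log N)^6$, where $D=N^{\eta/(C_1C_2)}$.
\end{proof}

\section{Proof of Theorems \ref{thmint}, \ref{thmreal} and \ref{thmunif}}\label{secmom}

We first improve (\ref{crude}) below the critical scale.

\begin{lem}\label{sub}
For each $\kappa>0$ there is $\delta_1>0$, depending only on $\kappa$, such that $\cN(\bN,c,N^{-2-\kappa})\ll_\kappa N^{2-\delta_1}$ uniformly in $\bN$ and $c$.
\end{lem}

\begin{proof}
We may assume that $N$ is large. Let $\varphi:\R\to[0,1]$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. For $K\ge1$ the function $\varphi(Ku)-K^{-1}\varphi(u)$ has integral zero. By Theorem \ref{thmcount} and (\ref{crude}),
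$$\cN\big(\bN,c,1/(2KN^2)\big)\ll K^{-1}N^2(\log N)^4+K^AN^{2-\delta}.$$
Take $K$ to be a sufficiently small power of $N$.
\end{proof}

There are $O((m+1)^3)$ dyadic boxes with $N^4=2^m$. So the lemma shows that $\mathfrak S(c)$ converges, and that its terms with $P_\bn>Y$ have sum $O(Y^{-\delta})$ for some absolute $\delta>0$.

\begin{proof}[Proof of Theorem \ref{thmunif}]
Let $K=T^\kappa$, where $\kappa>0$ is a small absolute constant. We may assume that $T$ is large and that $Y\le K^{1/3}$. Choose a smooth $w:\R\to[0,1]$ supported in $[1/K,1]$, equal to $1$ on $[2/K,1-1/K]$, with $w^{(k)}\ll_kK^k$. Heath-Brown's formula \cite{HB} for the fourth moment has error term $O(T^{7/8+\varepsilon})$. Together with H\"older's inequality and the bound $\cZ_Y\ll Y$, it shows that inserting the weight $w(t/T)$ changes our integral by $O(TK^{-1/2})$.

By Lemma \ref{afe} it is now enough to prove, uniformly in $c$, that
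\begin{equation}\label{goal}
\int w(t/T)\Big(\mathcal A(t)-\sum_{P_\bn\le Y}P_\bn^{-1/2}e^{-it\ell(\bn)}\Big)e^{ict}\,dt\ll TY^{-\delta}.
\end{equation}
Indeed, the dual term is $\omega$ times the conjugate of this integral with $\vartheta-c$ in place of $c$. The terms of $\mathcal A$ with $P_\bn\le Y$ cancel the finite sum up to $O(1)$, since $U(x)=1+O(x)$. The others contribute
$$T\sum_{P_\bn>Y}P_\bn^{-1/2}\int w(x)U\Big(\frac{P_\bn}{qT^2x^2}\Big)e^{-ixT(\ell(\bn)-c)}\,dx.$$
We divide this sum into dyadic boxes by means of $W_0$. The boxes with $N^2>TK$ are negligible by the decay of $U$.

Suppose that $N^2\le T/K^3$. Integration by parts shows that the integral over $x$ is negligible unless $|\ell(\bn)-c|\le K^2/T$, and $K^2/T\le N^{-2-\kappa}$. By Lemma \ref{sub} the box contributes $O(TN^{-\delta_1})$. As $N^4\gg Y$, these boxes contribute $O(TY^{-\delta_1/5})$ in all.

There remain $O((\log T)^4)$ boxes with $T/K^3<N^2\le TK$, in which $P_\bn>Y$ holds automatically. By the definition of $U$, such a box contributes
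$$\frac T{N^2}\cdot\frac1{2\pi i}\int_{(1)}\Big(\frac{qT^2}{N^4}\Big)^s\sum_\bn V_s'\big(N^2(\ell(\bn)-c)\big)\prod_jW^{s}(n_j/N_j)\,e^{s^2}\frac{ds}s,$$
where
$$W^{s}(x)=W_0(x)x^{-1/2-s},\qquad V_s(u)=\frac{iN^2}T\int w(x)x^{2s-1}e^{-ixuT/N^2}\,dx.$$
The function $V_s$ and its first $A+1$ derivatives are $O((|s|K)^{O(1)}(1+|u|)^{-2})$. Take a smooth $\varphi$ supported in $[-1,1]$ with $\sum_{m\in\Z}\varphi(u-m)=1$, and write $V_s'$ as the sum of the derivatives of $V_s(u)\varphi(u-m)$. Each of these has integral zero. Theorem \ref{thmcount}, with $c+m/N^2$ in place of $c$, bounds the sum over $\bn$ by $O((|s|K)^{O(1)}N^{2-\delta_0})$, where $\delta_0$ is the exponent in that theorem. If $\kappa$ is small enough, these boxes contribute $O(T^{1-\delta_0/3})$. This proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmint} and \ref{thmreal}]
Let $m(Y)$ be the least non-zero value of $|\ell(\bn)|$ or $|\ell(\bn)-\vartheta|$ with $P_\bn\le Y$. Take $c=0$ in Theorem \ref{thmunif}, integrate $\cZ_Y$ term by term, and use the remark following Lemma \ref{sub}. For an absolute $\delta\in(0,1/4)$ we obtain
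\begin{equation}\label{final}
I_\ba(T)=\sigma_\ba T+O\big(TY^{-\delta}+Y/m(Y)\big)\qquad(2\le Y\le T^\delta).
\end{equation}
Letting first $T$ and then $Y$ tend to infinity gives $I_\ba(T)\sim\sigma_\ba T$.

If $\ba\in\Z^4$, then $e^\vartheta$ is a fixed rational number and $e^{\ell(\bn)}$ is a quotient of positive integers not exceeding $Y^{\|\ba\|}$. Hence $m(Y)\gg Y^{-\|\ba\|}$, and the choice $Y=T^{\delta/\|\ba\|}$ proves Theorem \ref{thmint}.

If the $a_j$ are algebraic, we use $\sum a_j=0$ to write
$$\ell(\bn)=\sum_{j=1}^3a_j\log\frac{n_j}{n_4},\qquad\ell(\bn)-\vartheta=\sum_{j=1}^3a_j\log\frac{n_j|a_4|}{n_4|a_j|}.$$
These are linear forms, with fixed algebraic coefficients, in the logarithms of three algebraic numbers of bounded degree and logarithmic height $O(\log Y)$. By Baker \cite[Theorem 1]{Ba2}, for large $Y$ such a form is either zero or at least $\exp(-C(\log Y)^3(\log\log Y)^2)$ in absolute value, with $C$ depending on $\ba$. The error term in Theorem \ref{thmreal} follows from (\ref{final}) on taking $\log Y$ to be a small multiple of $(\log T)^{1/3}(\log\log T)^{-2/3}$.

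Suppose finally that $a_1,a_2,a_3$ are also linearly independent over $\mathbb Q$. Logarithms of algebraic numbers that are linearly independent over $\mathbb Q$ remain so over $\overline{\mathbb Q}$ \cite[Theorem 2.1]{Ba1}. On expressing the three logarithms in a basis of their rational span, we see that either form vanishes only when all three logarithms do. For $\ell(\bn)$ this means $n_1=\dots=n_4$. For $\ell(\bn)-\vartheta$ it is impossible, because $a_1/a_2$ is irrational. Thus $\sigma_\ba=\zeta(2)$.
\end{proof}

\end{document}
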